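\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{examples}[equation]{Examples}

\newcommand{\E}{\mathsf{E}}
\newcommand{\Lod}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\gr}{\operatorname{gr}}

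\begin{document}

\title{Tori, little discs and higher chromatic redshift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Loday construction of a commutative ring spectrum on a compact Lie group carries an action of that group. Rognes has predicted that the chromatic height of the homotopy fixed points exceeds that of the ring spectrum by the rank of the group. We prove this for tori of every rank, at every prime, and for all connective $p$-complete commutative ring spectra. The proof treats the torus as a framed manifold and takes place among algebras over a little discs operad. We also show that the prediction fails for every non-abelian compact connected Lie group.
\end{abstract}

\maketitle

An $\E_\infty$-ring spectrum $B$ and a space $X$ determine a new $\E_\infty$-ring $\Lod_XB$, the \emph{Loday construction}, which is the tensor of $B$ with $X$. For the circle this is $\THH(B)$, and the trace map $K(B) \to \THH(B)^{hS^1}$ is the main tool for observing that algebraic K-theory raises chromatic height by one. For the torus $T^n$, the iterated trace relates the $n$-fold iterated K-theory of $B$ to
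\[ \mathbf{H}_n(B) := (\Lod_{T^n}B)^{hT^n}. \]
These fixed points were studied by Brun, Carlsson, Douglas and Dundas \cite{BCD,CDD} as a possible means of detecting $n$ shifts of height at once. Rognes \cite{Rognes} proposed a general principle of \emph{higher redshift}: if $G$ is a compact Lie group of rank $n$ and $B$ has height $h$, then the fixed points of $G$ on $\Lod_GB$ should have height $h+n$. His formulation is informal, and we take it to refer to homotopy fixed points.

For $n = 1$ and $h \geq 1$ the prediction follows from the redshift theorem for K-theory \cite{BSY,Yuan} by trace methods. That theorem says nothing about lower bounds for $n > 1$, since the iterated trace is a ring map \emph{into} $\mathbf{H}_n(B)$. The closest earlier result known to us is due to Veen \cite{Veen}. He showed, for $p \geq 5$ and $n \leq p$, that $v_{n-1}$ has nonzero image in the connective Morava K-theory of $\mathbf{H}_n(\F_p)$. This concerns one ring and a bounded range of $n$, and it does not decide whether the powers of $v_{n-1}$ survive. Our main result settles the question for tori. (Heights are recalled in Section~\ref{sec:background}; the height of $\F_p$ is $-1$.)

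\begin{theorem} \label{thm:intro1}
Let $p$ be any prime and let $B$ be a nonzero $p$-complete connective $\E_\infty$-ring of finite height $h \geq -1$. Then, for every $n \geq 1$, the $\E_\infty$-ring $(\Lod_{T^n}B)^{hT^n}$ has height exactly $h+n$.
\end{theorem}

In particular, $K(n-1) \otimes \mathbf{H}_n(\F_p) \neq 0$ for all $n$ and $p$. The lower bound passes to every ring that maps to the homotopy fixed points, such as the genuine fixed points.

Arone and Ching \cite{AC} show that the powers of a framed $L$-manifold, with their diagonal maps, are induced from a module over the little $L$-discs operad $\E_L$. A construction that sees a framed manifold only through its diagonals therefore needs only an $\E_L$-structure as input. They apply this to Taylor towers. A similar statement holds for the Loday construction on $T^n$, which we assemble one circle at a time. Before each circle we change the ground ring along a map that preserves only a little discs structure, at a cost of two dimensions per circle.

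In Section~\ref{sec:even} this produces a $T^n$-equivariant map from the Loday construction to a ring with homotopy in even degrees. The ground rings that we use are those of Hahn, Raksit and Wilson \cite{HW,HRW}. The homotopy groups of $\Lod_{T^n}B$ itself are never computed. In the fixed points of the even ring for $\F_p$, the leading term of $v_i$ is a unit multiple of $\sum_j t_j\mu_j^{p^i}$. These are the elements considered by Rognes and Veen. The new point is that the \emph{determinant} of $n$ consecutive such forms is not nilpotent. In Section~\ref{sec:height} we deduce the following result, and from it Theorem~\ref{thm:intro1}.

\begin{theorem} \label{thm:intro2}
Let $B$ be an $\E_{2n+2}$-algebra over $\MU$ that has pure height $h$ in the sense of Definition~\ref{def:pure}. Then $K(h+n) \otimes \left(\int_{T^n}B\right)^{hT^n} \neq 0$.
\end{theorem}

Section~\ref{sec:nonabelian} concerns the remaining connected groups, for which the prediction is false. Write $\cO$ for the ring of integers in the completed algebraic closure of $\Q_p$. It has height $0$.

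\begin{theorem} \label{thm:intro3}
Let $G$ be a non-abelian compact connected Lie group of rank $r$. Suppose that $p$ does not divide the order of the Weyl group of $G$, or that $G = S^3$ and $p$ is arbitrary. Then $(\Lod_G\cO)^{hG}$ has height less than $r$.
\end{theorem}

\section{Background} \label{sec:background}

Fix a prime $p$. We write $\otimes$ for the smash product and $R_*$ for $\pi_*R$, and we call a spectrum \emph{even} if its odd homotopy groups vanish. Let $v_i \in \MU_{2p^i-2}$ be the coefficient of $x^{p^i}$ in the $p$-series, so that $v_0 = p$. We have $\MU_* = \Z[x_1,x_2,\dots]$, and for $i \geq 1$ the element $v_i$ is congruent modulo decomposables to $x_{p^i-1}$ times an integer prime to $p$.

The \emph{height} $\hgt(R)$ of a $p$-local $\E_\infty$-ring is the supremum of those $m \geq 0$ with $K(m) \otimes R \neq 0$, where $K(0) = \Q$. If there is no such $m$, the height is $-1$. We use the following results.
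\begin{enumerate}
  \item If $K(m) \otimes R = 0$, then $K(m+1) \otimes R = 0$ \cite{Hahn}.
  \item If $m \geq 1$ and $K(m) \otimes R \neq 0$, then there is an $\E_\infty$-map from $R$ to the height $m$ Lubin--Tate theory of an algebraically closed field \cite{BSY}.
  \item If $m \geq 1$ and $R$ is acyclic for both $K(m-1)$ and $K(m)$, then the algebraic K-theory of $R$ is $K(m)$-acyclic \cite{LMMT,CMNN}. (For rings, $K(m)$-acyclicity and telescopic acyclicity agree.)
\end{enumerate}

If $B$ is an $\E_L$-ring, then $\THH(B) = \int_{S^1}B$ is an $\E_{L-1}$-ring with circle action. Iterating gives the factorization homology $\int_{T^n}B$, an $\E_{L-n}$-ring on which $T^n$ acts. When $B$ is an $\E_\infty$-ring, there is an equivariant equivalence
\begin{equation} \label{eq:loday} \textstyle \int_{T^n}B \simeq \Lod_{T^n}B. \end{equation}
This is the counterpart for algebras of \cite[Prop.~3.17]{AC}; see \cite[Prop.~5.1]{AF}.

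By an \emph{$\E_L$-algebra} we mean an $\E_L$-algebra in $\MU$-modules. Let $A$ be an $\E_\infty$-algebra and let $A \to Y$ be a map of $\E_L$-algebras, with $L \geq 4$. We set
\[ \THH(Y/A) := \THH(Y/\MU) \otimes_{\THH(A/\MU)} A. \]
This is a relative tensor product of $\E_{L-1}$-algebras, and hence is an $\E_{L-2}$-algebra. It has a circle action, and it receives equivariant $\E_{L-2}$-maps from $\THH(Y)$ and from $A$, the latter with trivial action. The construction is functorial. So if $T^j$ acts on $Y$ and we are given a map $A \to Y^{hT^j}$, then $T^{j+1}$ acts on $\THH(Y/A)$.

Suppose that $T^j$ acts on an even $\E_2$-algebra $Y$, and put $R = Y^{hT^j}$. The homotopy fixed point spectral sequence collapses. Thus $R$ is even, the Euler classes $t_1,\dots,t_j \in R_{-2}$ form a regular sequence, and $R_*/(t) = Y_*$, where $(t)$ is the ideal that they generate. By completeness, an element of $R_0$ is a unit if its image in $Y_0$ is.

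Now suppose that $A$, $Y$ and $\THH(Y/A)$ are even, and let $I$ be the kernel of $A_* \to Y_*$. The image of $f \in I$ in $\pi_*\THH(Y/A)^{hS^1}$ is divisible by $t$, and the formula
\begin{equation} \label{eq:sigma} f \equiv t \cdot \sigma^2f \pmod{t^2} \end{equation}
defines a natural $A_*$-linear map $\sigma^2 : I/I^2 \to \pi_{*+2}\THH(Y/A)$. Up to sign, it is the usual double suspension \cite[Lem.~A.4.1]{HW}. In $\pi_*\THH(\F_p/\MU)$, with $\mu := \sigma^2p$, we have
\begin{equation} \label{eq:bokstedt} \sigma^2v_i = c_i\,\mu^{p^i} \quad \text{for some } c_i \in \F_p^\times. \end{equation}
This is a form of B\"okstedt periodicity \cite{Bokstedt}; compare \cite[\S2]{HW}. Indeed, the Milnor generator of degree $2p^i-1$ in $\pi_*(\F_p \otimes \F_p)$ suspends to a unit multiple of $\mu^{p^i}$ in $\pi_*\THH(\F_p)$. Its image in $\pi_*(\F_p \otimes_{\MU} \F_p)$ is a unit multiple of $\sigma v_i$ modulo decomposables.

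Finally, put $W_k := \Omega^\infty\Sigma^{2k}\MU$ for $k \geq 0$. The integral homology of each component of $W_k$ is polynomial on generators of even degree \cite{Wilson,RW}. A \emph{Wilson space} is a weak product $W$ of any set of spaces $W_k$. The $\E_\infty$-algebra $\MU[W] := \MU \otimes \Sigma^\infty_+W$ is connective and even. Its homotopy is obtained from $\MU_*$ by adjoining polynomial generators, together with one Laurent generator for each factor $W_0$.

\section{An even ring under the Loday construction on a torus} \label{sec:even}

Our construction applies to the following class of rings.

\begin{definition}
An $\E_L$-algebra $B$, with $L \geq 2$, is \emph{quasi-lci} if it is connective and even, $B_0$ is a local ring whose residue field has characteristic $p$, and the cotangent complex $\mathbb{L}_{B_*/\Z}$ has Tor-amplitude in homological degrees $[0,1]$.
\end{definition}

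Every field $k$ of characteristic $p$ is quasi-lci. The aim of this section is the following result.

\begin{theorem} \label{thm:even}
Let $B$ be a quasi-lci $\E_{2n+2}$-algebra with residue field $k$. Then there are even $\E_2$-algebras $Y$ and $Y'$ with $T^n$-action, an equivariant ring map $\int_{T^n}B \to Y$, an equivariant $\E_2$-algebra map $Y \to Y'$, and elements $\mu_1,\dots,\mu_n \in \pi_2Y'$, such that:
\begin{enumerate}
  \item $Y_*$ is flat over $B_*$, and $B_* \to Y'_*$ factors through $k$;
  \item for each $i \geq 0$, we have, in $\pi_*(Y')^{hT^n}$,
  \[ v_i \equiv c_i \sum_{j=1}^n \mu_j^{p^i}t_j \pmod{(t)^2}; \]
  \item the Moore determinant $\delta := \det\bigl(\mu_j^{p^i}\bigr)_{0 \leq i < n,\; 1 \leq j \leq n}$ is not nilpotent in $Y'_*$.
\end{enumerate}
\end{theorem}

We build $Y$ and $Y'$ by alternating two operations. The first chooses a ground ring that surjects onto the ring built so far. The second takes $\THH$ relative to that ground ring.

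\subsection*{Choosing a ground ring}

\begin{lemma} \label{lem:base}
Let $L \geq 2$ be even, and let $T^j$ act on a quasi-lci $\E_L$-algebra $Y$. Let $W'$ be a Wilson space, possibly a point. Then any $\E_L$-algebra map $\MU[W'] \to Y^{hT^j}$ extends to an $\E_L$-algebra map
\[ A = \MU[W' \times W''] \to Y^{hT^j}, \]
for some Wilson space $W''$, such that $A_* \to Y_*$ is surjective.
\end{lemma}
\begin{proof}
Put $R = Y^{hT^j}$. The local ring $Y_0$ is generated by its units. So $Y_*$ is generated by homogeneous elements $a_\alpha$, of degrees $2k_\alpha \geq 0$, which are units when $k_\alpha = 0$. Each lifts to $R_*$, and so determines a class in $\pi_{2k_\alpha}\GL_1(R)$. Let $W''$ be the weak product of the spaces $W_{k_\alpha}$.

For a Wilson space $W$, an $\E_L$-algebra map $\MU[W] \to R$ amounts to a based map $B^LW \to B^L\GL_1(R)$ of $L$-fold deloopings. We therefore have to extend a given map along the inclusion
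\[ B^LW' \vee \bigvee_\alpha S^{2k_\alpha+L} \longrightarrow B^L(W' \times W''), \]
where the spheres are the bottom cells of the factors of $B^LW''$. Since $L$ is even, $B^LW_k = W_{k+L/2}$. Hence the relative homology of this inclusion is free and concentrated in even degrees. The space $B^L\GL_1(R)$ is simply connected and has homotopy only in even degrees. All the obstruction groups vanish, and the resulting map has each $a_\alpha$ in its image.
\end{proof}

\subsection*{Adding one circle}

\begin{lemma} \label{lem:circle}
Let $Y$ be a quasi-lci $\E_L$-algebra, $L \geq 4$. Let $A = \MU[W] \to Y$ be an $\E_L$-algebra map, with $W$ a Wilson space, that is surjective on homotopy groups with kernel $I$. Then:
\begin{enumerate}
  \item $\THH(Y/A)$ is a quasi-lci $\E_{L-2}$-algebra;
  \item $\pi_*\THH(Y/A)$ is flat over $Y_*$;
  \item the $Y_*$-linear map $\sigma^2: I/I^2 \to \pi_{*+2}\THH(Y/A)$ is injective.
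\end{enumerate}
\end{lemma}
\begin{proof}
The complex $\mathbb{L}_{A_*/\Z}$ is a free module, so $\mathbb{L}_{Y_*/A_*}$ has Tor-amplitude in $[0,1]$. Because $A_* \to Y_*$ is surjective, it follows that $\mathbb{L}_{Y_*/A_*} \simeq (I/I^2)[1]$ with $I/I^2$ flat over $Y_*$. The Hochschild--Kostant--Rosenberg filtration then identifies derived Hochschild homology with a divided power algebra:
\[ \HH_*(Y_*/A_*) \cong \Gamma_{Y_*}(I/I^2), \qquad I/I^2 = \HH_2. \]

Filter $\MU$, $A$ and $Y$ by their Whitehead towers. The associated graded of $Y$ is the ordinary commutative ring $Y_*$, as $L \geq 2$. We obtain a circle-equivariant multiplicative filtration of $\THH(Y/A)$, and a spectral sequence from $\HH_*(Y_*/A_*)$ to $S := \pi_*\THH(Y/A)$. It is concentrated in even total degrees, so it collapses. Thus $S$ is even and has an exhaustive multiplicative filtration
\[ Y_* = F_0 \subseteq F_1 \subseteq \cdots, \qquad \gr S \cong \Gamma_{Y_*}(I/I^2). \]
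This proves (2), and shows that $S_0 = Y_0$. Since the filtration is equivariant, $\sigma^2f$ lies in $F_1$, and its class in $F_1/F_0$ is given by the same formula (\ref{eq:sigma}) in $\HH(Y_*/A_*)$. That class is $\pm f \in I/I^2$, which proves (3).

It remains to bound $\mathbb{L}_{S/\Z}$. Over a $p$-local ring, a divided power algebra on one generator is the quotient of a polynomial ring on $y_0,y_1,\dots$ by a regular sequence of elements $y_i^p - pe_iy_{i+1}$, with $e_i \in \Z_{(p)}^\times$. A flat module is a filtered colimit of finite free modules. Hence $\mathbb{L}_{\gr S/Y_*}$ has Tor-amplitude in $[0,1]$, and therefore so does $\mathbb{L}_{\gr S/\Z}$.

Let $M$ be a cyclic $S$-module with the quotient filtration. Let $\tilde{S}$ and $\tilde{M}$ be the Rees constructions over $\Z[\tau]$, and put $X = \mathbb{L}_{\tilde{S}/\Z[\tau]} \otimes_{\tilde{S}} \tilde{M}$. This is a complex of non-negatively graded $\Z[\tau]$-modules, and $X/\tau = \mathbb{L}_{\gr S/\Z} \otimes \gr M$ has no homology above degree $1$. By the graded Nakayama lemma, neither does $X$. Multiplication by $\tau-1$ is injective on graded modules, so the same holds for $X/(\tau-1) = \mathbb{L}_{S/\Z} \otimes_S M$. This proves (1).
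\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
We construct, for $0 \leq j \leq n$, a $T^j$-equivariant map $Y_j \to Y'_j$ of quasi-lci $\E_{2(n-j)+2}$-algebras. For $j = 0$ we take $B \to k$. Given the map for some $j < n$, apply Lemma~\ref{lem:base} first to $Y_j$ and then to $Y'_j$. This gives a commutative square
\[ \begin{array}{ccc} A_j & \longrightarrow & Y_j^{hT^j} \\ \downarrow & & \downarrow \\ A'_j & \longrightarrow & (Y'_j)^{hT^j} \end{array} \]
in which $A_j \to A'_j$ is induced by an inclusion of Wilson spaces, and in which $A_j \to Y_j$ and $A'_j \to Y'_j$ are surjective on homotopy groups. Set
\[ Y_{j+1} := \THH(Y_j/A_j), \qquad Y'_{j+1} := \THH(Y'_j/A'_j). \]
These are quasi-lci by Lemma~\ref{lem:circle}. An equivariant ring map $\int_{T^j}B \to Y_j$ induces an equivariant ring map
\[ \textstyle \int_{T^{j+1}}B = \THH\bigl(\int_{T^j}B\bigr) \to \THH(Y_j) \to Y_{j+1}. \]
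Put $Y = Y_n$ and $Y' = Y'_n$. Part (1) follows from Lemma~\ref{lem:circle}(2) and the construction.

For $1 \leq j \leq n$, the non-equivariant algebra map $\F_p \to k \to Y'_{j-1}$ induces a map
\[ \THH(\F_p/\MU) \to \THH(Y'_{j-1}/A'_{j-1}) = Y'_j \]
that is equivariant for the $j$-th circle. Let $\mu_j$ be the image of $\mu$, in $Y'_j$ and in the later stages. By (\ref{eq:bokstedt}) and naturality,
\begin{equation} \label{eq:muj} \sigma^2v_i = c_i\,\mu_j^{p^i} \quad \text{in } \pi_*\THH(Y'_{j-1}/A'_{j-1}). \end{equation}
The element $v_i$ vanishes in $Y'_*$, so in $\pi_*(Y')^{hT^n}$ it is congruent modulo $(t)^2$ to a linear form in the $t_j$. The coefficient of $t_j$ is found by restricting to the $j$-th circle. Since $Y'_j \to Y'$ is $T^j$-equivariant, (\ref{eq:sigma}) and (\ref{eq:muj}) give part (2).

For part (3), let $\delta_j \in \pi_*Y'_j$ be the Moore determinant of $\mu_1,\dots,\mu_j$, with $\delta_0 = 1$. We show by induction on $j$ that $\delta_j^{p^r} \neq 0$ for all $r \geq 1$. We are in characteristic $p$, so $\delta_j^{p^r}$ is the determinant of the matrix $(\mu_l^{p^{i+r}})$. Expanding along the last column and using (\ref{eq:muj}), we get
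\[ \delta_j^{p^r} = \sum_{i=0}^{j-1} d_i\,\mu_j^{p^{i+r}} = \sigma^2(f), \qquad f := \sum_{i=0}^{j-1} c_{i+r}^{-1}\,d_i\,v_{i+r} \in I/I^2. \]
Here $d_i \in \pi_*Y'_{j-1}$, $d_{j-1} = \delta_{j-1}^{p^r}$, and $I$ is the kernel of $\pi_*A'_{j-1} \to \pi_*Y'_{j-1}$.

Put $m = j-1+r$. Extend the derivation $\partial/\partial x_{p^m-1}$ of $\MU_*$ to $\pi_*A'_{j-1}$ by sending the remaining generators to zero. It induces a $\pi_*Y'_{j-1}$-linear map $I/I^2 \to \pi_*Y'_{j-1}$. This map kills $v_i$ for $i < m$, for degree reasons, and takes $v_m$ to an integer prime to $p$. So it takes $f$ to a unit multiple of $\delta_{j-1}^{p^r}$, which is nonzero by induction. Thus $f \neq 0$, and $\delta_j^{p^r} \neq 0$ by Lemma~\ref{lem:circle}(3).
\end{proof}

\section{The height of the homotopy fixed points} \label{sec:height}

We now use Theorem~\ref{thm:even} to prove Theorems~\ref{thm:intro2} and~\ref{thm:intro1}. After $\delta$ has been inverted, any $n$ consecutive classes $v_i$, suitably corrected, can replace the Euler classes as local coordinates. The fixed points therefore contain a curve along which the formal group has height $h+n$.

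\begin{definition} \label{def:pure}
A quasi-lci algebra $B$ has \emph{pure height $h$} if one of the following holds.
\begin{enumerate}
  \item[(a)] $h \geq -1$, the sequence $v_0,\dots,v_h$ is regular in $B_*$, and $v_i \in (v_0,\dots,v_h)$ for all $i > h$.
  \item[(b)] $h \geq 2$ and $B_* = B_0[u]$ with $|u| = 2$. Moreover, $v_h = \epsilon u^{p^h-1}$ for a unit $\epsilon \in B_0$, and $v_i = u_iu^{p^i-1}$ for $1 \leq i < h$, where $p,u_1,\dots,u_{h-1}$ is a regular sequence in the maximal ideal of $B_0$.
\end{enumerate}
In case (b) too, $v_i \in (v_0,\dots,v_h)$ for all $i > h$.
\end{definition}

\begin{examples} \label{ex:pure}
The following are $\E_\infty$-algebras of pure height.
\begin{enumerate}
  \item A field of characteristic $p$ has pure height $-1$.
  \item A valuation ring $V$ of mixed characteristic $(0,p)$ has pure height $0$. Indeed, $\mathbb{L}_{V/\Z_{(p)}}$ has no homology above degree $1$ and has torsion-free $H_1$ \cite[Thm.~6.5.8]{GR}. This gives the required Tor-amplitude, since $V$ has weak dimension at most $1$.
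  \item Let $e$ be the connective cover of a Lubin--Tate theory of height $h \geq 1$, with any $\E_\infty$-map $\MU \to e$. Then $e$ has pure height $h$. It is quasi-lci because $\Z_{(p)} \to e_*$ is a regular homomorphism. Condition (a) holds if $h = 1$. Condition (b) holds if $h \geq 2$, since $p$ and the elements $v_iu^{1-p^i}$, $1 \leq i < h$, form a regular system of parameters for $e_0$.
\end{enumerate}
Any $\E_L$-algebra with homotopy ring $\Z_{(p)}[v_1,\dots,v_h]$ also has pure height $h$, provided that the higher $v_i$ lie in $(v_0,\dots,v_h)$.
\end{examples}

The rings below are not noetherian, so some care is needed in passing from algebra to topology. A sequence is \emph{Koszul-regular} if its Koszul complex has no homology in positive degrees. Regular sequences are Koszul-regular, and the property is preserved when a sequence is transformed by an invertible matrix.

\begin{lemma} \label{lem:curve}
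Let $R$ be an even $p$-local $\E_2$-algebra, and let $\Lambda$ be the graded localization of $R_*$ at a homogeneous prime $\mathfrak{p}$. Let $y_0,\dots,y_N$ be a Koszul-regular sequence of homogeneous elements of $\mathfrak{p}\Lambda$, and put $J = (y_0,\dots,y_{N-1})$. Suppose that $v_0,\dots,v_{N-1} \in J$, and that $v_N$ is congruent modulo $J$ to a unit times a positive power of $y_N$. Then $K(N) \otimes R \neq 0$.
\end{lemma}
\begin{proof}
After multiplying by units, we may assume that the $y_i$ come from $R_*$. Consider the $R$-module
\[ M := R/y_0 \otimes_R \cdots \otimes_R R/y_{N-1} \otimes_R R_{\mathfrak{p}}. \]
Its cell filtration gives a finite spectral sequence from the Koszul homology $H_*(y_0,\dots,y_{N-1};\Lambda)$ to $M_*$. In particular, a power of $J$ annihilates $M_*$.

By hypothesis, $y_N$ acts bijectively on this Koszul homology in positive degrees, and injectively on $\Lambda/J$. So $y_0,\dots,y_{N-1},y_N^{s+1}$ is Koszul-regular for each $s$, and the corresponding spectral sequence gives
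\[ \pi_*(M/y_N^{s+1}) \cong \Lambda/(J,y_N^{s+1}). \]
The element $y_N^s$ is nonzero here, because $y_N$ is neither a zero-divisor nor a unit in $\Lambda/J$. It follows that no power of $y_N$ kills $1 \in M_0$. Hence no power of $v_N$ does, and $M' := M[v_N^{-1}]$ is nonzero.

The elements $v_0,\dots,v_{N-1}$ act nilpotently on $M'_*$, so the iterated cofibre $M'/(v_0,\dots,v_{N-1})$ is nonzero. This cofibre is $M' \otimes_{\MU} P$, where $P = v_N^{-1}\MU_{(p)}/(v_0,\dots,v_{N-1})$. The bar construction then shows that $M' \otimes P \neq 0$. Now $P$ has the same Bousfield class as $K(N)$ \cite[Thm.~2.1]{Ravenel}, and $M'$ is a retract of $R \otimes M'$. So $K(N) \otimes R \neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro2}]
Take $Y$ and $Y'$ from Theorem~\ref{thm:even}, and put
\[ N = h+n, \qquad R = Y^{hT^n}, \qquad R' = (Y')^{hT^n}. \]
There is a ring map $(\int_{T^n}B)^{hT^n} \to R$, so it is enough to verify the hypotheses of Lemma~\ref{lem:curve} for $R$. Choose a homogeneous prime of $Y'_*$ that does not contain $\delta$. Let $\mathfrak{p}$ be its preimage in $R_*$, and let $\Lambda$ be the localization.

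For homogeneous $b \in B_*$, we write $\tilde{b} \in R_*$ for a chosen lift of its image in $Y_* = R_*/(t)$. If $b$ vanishes in $k$, then $\tilde{b}$ lies in $\mathfrak{p}$, and its image in $R'_*$ lies in $(t)$.

For $h < i \leq N$, write $v_i = \sum_{l \leq h} b_{il}v_l$ in $B_*$. The $b_{il}$ have positive degree. Put
\[ w_i := v_i - \sum_{l \leq h} \tilde{b}_{il}v_l \in R_*. \]
Then $w_i$ lies in $(t)$, say $w_i = \sum_j a_{ij}t_j$. In $R'_*$, both $\tilde{b}_{il}$ and $v_l$ lie in $(t)$, so $w_i \equiv v_i$ modulo $(t)^2$. By Theorem~\ref{thm:even}(2), the image of $a_{ij}$ in $Y'_*$ is $c_i\mu_j^{p^i}$. The image of $\det(a_{ij})$ is therefore a unit multiple of $\delta^{p^{h+1}}$. We conclude that
\begin{equation} \label{eq:basis1} (w_{h+1},\dots,w_N) \text{ is obtained from } (t_1,\dots,t_n) \text{ by an invertible matrix over } \Lambda. \end{equation}

Suppose that $B$ satisfies condition (a). Since $Y_*$ is flat over $B_*$, the sequence $t_1,\dots,t_n,v_0,\dots,v_h$ is regular in $\Lambda$. By (\ref{eq:basis1}), the sequence $v_0,\dots,v_h,w_{h+1},\dots,w_N$ is Koszul-regular, and hence so is $v_0,\dots,v_N$. Lemma~\ref{lem:curve} applies with $y_i = v_i$.

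Now suppose that $B$ satisfies condition (b), and put $q = p^h-1 \geq 3$. The elements
\[ g_h := v_h - \tilde{\epsilon}\tilde{u}^{q}, \qquad g_i := v_i - \tilde{u}_i\tilde{u}^{p^i-1} \quad (1 \leq i < h) \]
lie in $(t)$. In $R'_*$ we have $\tilde{u} \in (t)$, so $g_h \equiv v_h$ modulo $(t)^2$. The argument above, now with determinant a unit multiple of $\delta^{p^h}$, shows that
\begin{equation} \label{eq:basis2} (g_h,w_{h+1},\dots,w_{N-1}) \text{ is obtained from } (t_1,\dots,t_n) \text{ by an invertible matrix over } \Lambda. \end{equation}
Working modulo $(w_{h+1},\dots,w_{N-1})$, we can therefore write
\[ g_i \equiv \beta_ig_h \quad (1 \leq i < h), \qquad w_N \equiv \beta g_h, \]
with $\beta_i,\beta \in \Lambda$. By (\ref{eq:basis1}) and (\ref{eq:basis2}), we can take $\beta$ to be a unit: up to sign, it is the ratio of the two determinants. Define
\[ y_0 = p, \qquad y_i = \tilde{u}_i - \beta_i\tilde{\epsilon}\tilde{u}^{\,p^h-p^i} \quad (1 \leq i < h), \qquad y_h = v_h, \]
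\[ y_i = w_i \quad (h < i < N), \qquad y_N = \tilde{u}. \]
By flatness, $t_1,\dots,t_n,p,\tilde{u}_1,\dots,\tilde{u}_{h-1},\tilde{u}$ is a regular sequence in $\mathfrak{p}\Lambda$. The sequence $y_0,\dots,y_N$ is obtained from it by the substitution (\ref{eq:basis2}), by adding multiples of $\tilde{u}$ to other terms, and by reordering. It is therefore Koszul-regular.

Modulo $(y_h,\dots,y_{N-1})$ we have $g_h \equiv -\tilde{\epsilon}\tilde{u}^q$, and hence
\[ v_i \equiv \tilde{u}_i\tilde{u}^{p^i-1} - \beta_i\tilde{\epsilon}\tilde{u}^q = \tilde{u}^{p^i-1}y_i \qquad (1 \leq i < h). \]
So $v_0,\dots,v_h$ lie in $J = (y_0,\dots,y_{N-1})$. By the definition of the $w_i$, so do $v_{h+1},\dots,v_{N-1}$, and
\[ v_N \equiv w_N \equiv -\beta\tilde{\epsilon}\,y_N^q \pmod{J}. \]
Lemma~\ref{lem:curve} applies once more.
\end{proof}

The matching upper bound is a formal consequence of known results, and it does not require connectivity.

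\begin{proposition} \label{prop:upper}
For any $p$-local $\E_\infty$-ring $S$, we have $\hgt \mathbf{H}_n(S) \leq \hgt S + n$.
\end{proposition}
\begin{proof}
The trace $K(S) \to \mathbf{H}_1(S)$ is a map of $\E_\infty$-rings \cite{BGT}, so the case $n = 1$ follows from fact (3) of Section~\ref{sec:background}. The equivariant map $\mathbf{H}_{n-1}(S) \to \Lod_{T^{n-1}}S$ induces a ring map $\mathbf{H}_1(\mathbf{H}_{n-1}(S)) \to \mathbf{H}_n(S)$, and the general case follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro1}]
By Proposition~\ref{prop:upper}, we need only show that $K(h+n) \otimes \mathbf{H}_n(B) \neq 0$. By (\ref{eq:loday}) and Theorem~\ref{thm:intro2}, it suffices to find an $\E_\infty$-ring map from $B$ to one of the algebras of pure height $h$ in Examples~\ref{ex:pure}.

Since $B$ is connective, nonzero and $p$-complete, the ring $B_0$ is nonzero and $p$ lies in its Jacobson radical. If $h = -1$, we map $B$ to a residue field of $B_0$.

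If $h = 0$, then $p$ is not nilpotent in $B_0$. Choose a prime $\mathfrak{q}$ that does not contain $p$, and a maximal ideal $\mathfrak{m} \supseteq \mathfrak{q}$. We map $B$ to a valuation ring that dominates $(B_0/\mathfrak{q})_{\mathfrak{m}}$ in its fraction field.

If $h \geq 1$, then $K(h) \otimes \MU \otimes B \neq 0$ by the K\"unneth theorem. By fact (2) of Section~\ref{sec:background}, $\MU \otimes B$ maps to a Lubin--Tate theory of height $h$, and hence to its connective cover.
\end{proof}

\begin{example}
Let $B$ be any connective $\E_{n+1}$-ring with $B_0/p \neq 0$, for instance a Moore spectrum with such a structure. Then $B$ maps to a field $k$ of characteristic $p$, and (\ref{eq:loday}) gives a ring map $(\int_{T^n}B)^{hT^n} \to \mathbf{H}_n(k)$. So $(\int_{T^n}B)^{hT^n}$ is not $K(n-1)$-acyclic.
\end{example}

\begin{remark}
Both hypotheses on $B$ in Theorem~\ref{thm:intro1} are needed. If $B = \Q$, then $\mathbf{H}_n(B)$ is rational. If $B$ is a Lubin--Tate theory of height $h$, then $\mathbf{H}_n(B)$ is a limit of $B$-local spectra, and so again has height $h$.
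\end{remark}

\section{Non-abelian groups} \label{sec:nonabelian}

We now prove Theorem~\ref{thm:intro3}. The essential case is $G = S^3$, where we compare the $p$-th power map of the circle $S^1 \subset S^3$ with the fact that this circle bounds a disc.

In the next proposition all spectra are $p$-completed, which does not affect $K(1)$-acyclicity. Let $\theta: \Ainf \to \cO$ be Fontaine's map, with kernel generated by $\xi = p - [p^\flat]$, and let $\varphi$ be the Frobenius of $\Ainf$. Note that $\varphi(\xi) \equiv \xi^p$ modulo $p$, and that $\theta\varphi(\xi) = p - p^p$. By \cite[\S6.1]{BMS}, we have
\[ \pi_*\THH(\cO) = \cO[\mu], \qquad \pi_*\THH(\cO)^{hS^1} = \Ainf[\mu,t]/(\mu t - \xi), \]
\[ \pi_*\THH(\cO)^{tS^1} = \Ainf[t^{\pm 1}], \qquad \pi_*\THH(\cO)^{tC_p} = (\Ainf/\varphi(\xi))[t^{\pm 1}]. \]
Moreover, the cyclotomic Frobenius $\phi: \THH(\cO) \to \THH(\cO)^{tC_p}$ takes $\mu$ to a unit.

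\begin{proposition} \label{prop:S3}
Let $Y = \Lod_{S^3}\cO$. Then $Y^{hS^1}$ and $Y^{hS^3}$ are $K(1)$-acyclic.
\end{proposition}
\begin{proof}
We have $\Lod_{S^{j+1}}\cO \simeq \cO \otimes_{\Lod_{S^j}\cO} \cO$. So $\pi_*\Lod_{S^2}\cO$ is exterior on a class of degree $3$, and $Y_*$ is concentrated in degrees divisible by $4$, with $Y_0 = \cO$. In particular, the equivariant map $\iota: \THH(\cO) \to Y$ kills $\mu$.

We first show that $p = 0$ in $\pi_0Y^{tC_p}$. The $C_p$-orbit of a point of $S^3$ determines an equivariant map $\cO^{\otimes p} \to Y$. Composing with the Tate diagonal gives an $\E_\infty$-map $\cO \to Y^{tC_p}$. As the point varies, these maps assemble into an $\E_\infty$-map $\gamma: Y \to Y^{tC_p}$. It is equivariant when $S^1$ acts on the target through $S^1/C_p$.

Let $\psi$ be the self-map of $\THH(\cO)$ induced by the $p$-th power map of $S^1$. By the description of $\phi$ in \cite[Cor.~IV.2.3]{NS}, the equivariant $\E_\infty$-maps
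\[ \gamma \circ \iota \quad \text{and} \quad \iota^{tC_p} \circ \phi \circ \psi \]
have the same restriction to $\cO$. By the universal property of $\THH$, they agree. The class $\mu$ is primitive for the pinch map of the circle, for degree reasons, so $\psi(\mu) = p\mu$. Evaluating both maps on $\mu$, we find that $p$ times a unit is zero in $\pi_*Y^{tC_p}$, as claimed.

Put $R = Y^{hS^1}$. Since $Y$ is connective and even, $R$ and $Y^{tS^1}$ are even and $\pi_0Y^{tS^1} = R_0$. For both $\THH(\cO)$ and $Y$, the $C_p$-Tate construction is the cofibre of the Euler class $[p](t)$ acting on the $S^1$-Tate construction. The formulas above show that $[p](t)/t$ generates the ideal $(\varphi(\xi))$ of $\Ainf$. Hence $\pi_0Y^{tC_p} = R_0/\varphi(\xi)$, and we can write
\[ p = \varphi(\xi)\,y, \qquad y \in R_0. \]
In $Y_0 = \cO$ this reads $p = (p-p^p)\bar{y}$. So $\bar{y}$ is a unit, and therefore $y$ is a unit. It follows that $\xi^p \in pR_0$.

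Choose a complex orientation of the even ring $\THH(\cO)^{hS^1}$, and write $v_1 = a\mu^{p-1}$ with $a \in \Ainf$. The ring $\THH(\cO)$ is a $\Z$-algebra, so its formal group is additive, and $v_1$ is divisible by $p$ there. Thus $a \in (p,\xi)$, and so $v_1^p \in pR_*$. This shows that $K(1) \otimes R = 0$.

Finally, $Y^{hS^3}$ is even, and $R$ is a free module over it on the classes $1$ and $t$. So it too is $K(1)$-acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro3}]
For $G = S^3$, the result follows from Proposition~\ref{prop:S3} and fact (1) of Section~\ref{sec:background}. Now let $G$ be general, with maximal torus $T$, and suppose that $p$ does not divide the order of the Weyl group. Then $p$ is odd.

A root of $G$ gives a homomorphism $\rho: S^3 \to G$ that takes $S^1$ into $T$ with kernel of order at most $2$. Choose a subtorus $T'$ of rank $r-1$ with $T = \rho(S^1) \times T'$. The map
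\[ S^3 \times T' \to G, \qquad (g,s) \mapsto s\rho(g), \]
is equivariant for the left actions of $S^1 \times T'$. With $Y = \Lod_{S^3}\cO$, we obtain ring maps
\[ \mathbf{H}_{r-1}(Y^{hS^1}) \to (\Lod_{T'}Y)^{h(S^1 \times T')} \to (\Lod_G\cO)^{h(S^1 \times T')} \simeq (\Lod_G\cO)^{hT}. \]
The last equivalence holds because $p$ is odd. By Propositions~\ref{prop:S3} and~\ref{prop:upper}, the source has height at most $r-1$, and hence so does the target. The Euler characteristic of $G/T$ is prime to $p$, so the transfer exhibits $(\Lod_G\cO)^{hG}$ as a retract of $(\Lod_G\cO)^{hT}$.
\end{proof}

We have not determined the exact height for a general non-abelian group. The results above suggest that the rank should be replaced by the dimension of the centre.

\begin{conjecture} \label{conj:centre}
Let $G$ be a compact connected Lie group with centre $Z$, and let $B$ be a $p$-complete connective $\E_\infty$-ring of height $h \geq 0$. Then $(\Lod_GB)^{hG}$ has height $h + \dim Z$.
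\end{conjecture}

\begin{remark}
Suppose that $p$ does not divide the order of the Weyl group. Then the identity component of $Z$ maps to the torus $G/[G,G]$ by an isogeny of degree prime to $p$. The projection $G \to G/[G,G]$ therefore gives a ring map $(\Lod_GB)^{hG} \to \mathbf{H}_{\dim Z}(B)$, and Theorem~\ref{thm:intro1} supplies the lower bound in Conjecture~\ref{conj:centre}. Together with Theorem~\ref{thm:intro3}, this confirms the conjecture for $B = \cO$, odd $p$, and groups of semisimple rank one, such as $U(2)$. The upper bound remains open in general.
\end{remark}

\end{document}
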